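\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\ee}{\mathbf e}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
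\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{The cohomological dimension of Siegel modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14K10, 14F17, 11F46, 13D45}
\keywords{Cohomological dimension, moduli of abelian varieties, Fourier--Jacobi series, partially ample divisors, local cohomology}

\begin{document}

\begin{abstract}
A variety covered by $k$ affine open sets has no coherent cohomology in degree $k$ or above. For the moduli space $\cA_g$ of principally polarized complex abelian varieties, topology forces coherent cohomology in some degree at least $g(g-1)/2$. How much higher can it go? We prove that it goes no higher: the cohomological dimension of $\cA_g$ is exactly $g(g-1)/2$. We also show that the boundary of the perfect cone compactification is a $g(g-1)/2$-ample divisor, and we extend the convergence of formal Fourier--Jacobi series to higher cohomology.
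\end{abstract}

\maketitle

\section{Introduction}

An affine variety has no higher coherent cohomology, while a projective variety of dimension $n$ has some in degree $n$. Most moduli spaces lie between these extremes. Their position is measured by the \emph{cohomological dimension} $\cd(X)$, the largest $i$ such that $H^i(X,\cF)\neq0$ for some coherent algebraic sheaf $\cF$. Let $\cA_g=\Sp_{2g}(\ZZ)\backslash\HH_g$ be the moduli space of principally polarized abelian varieties over $\CC$. Its dimension is $n=g(g+1)/2$.

\begin{ques}\label{q-main}
What is the cohomological dimension of $\cA_g$?
\end{ques}

This question belongs with those on affine coverings and complete subvarieties of $\cA_g$; see the survey \cite{Gru}. The lower bound $n-g=g(g-1)/2$ is a standard consequence of the work of Borel and Serre \cite{BS}. Upper bounds have been harder to find. Bruinier and Raum \cite{BR2} showed that a bound on the number of affine charts forces formal Siegel modular forms to converge, and they verified that bound for $2\le g\le4$. Fan \cite{Fan} proved that $\cd(\cA_g)\le n-2$ for all $g\ge2$. This is the best general upper bound that we know of.

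We answer Question~\ref{q-main} for every $g$. Recall that a line bundle $L$ on a projective variety is \emph{$q$-ample} if, for each coherent sheaf $\cF$, we have $H^i(\cF\otimes L^m)=0$ for all $i>q$ and $m\gg0$.

\begin{thm}\label{thm-main}
Let $g\ge1$.
\begin{enumerate}
\item For every arithmetic subgroup $\Gamma\subseteq\Sp_{2g}(\QQ)$,
\[\cd(\Gamma\backslash\HH_g)=\frac{g(g-1)}2.\]
\item For $g\ge2$, the boundary divisor of the perfect cone compactification of $\cA_g$ is $q$-ample if and only if $q\ge g(g-1)/2$.
\end{enumerate}
\end{thm}

Our strategy has parallels in the work of Dufresne and Jeffries \cite{DJ} on injective maps. They bound the number of equations of a closed set, the separating variety, by finding the last degree in which its complement has cohomology. To do so they break the set into simpler pieces and follow the resulting long exact sequences. Where coherent cohomology gives no answer, they turn to a topological theory. We take for the closed set the boundary of the Satake compactification, whose equations are the cusp forms. The simpler pieces are Siegel varieties of genus $g-1$. The comparison with topology is used in both directions: it gives the lower bound, as in \cite{DJ}, and we show that any coherent cohomology above that bound would have to be topological too.

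The upper bound has two steps. First we filter modular forms by their orders of vanishing along the boundary. By induction on $g$, this shows that cohomology in degrees above $n-g$ is finite dimensional and has the growth of the sections of a vector bundle. Such filtrations, together with the theta decomposition, were used for global sections by Aoki \cite{Aok} and by Bruinier and Raum \cite{BR1}. To treat higher cohomology we let the orders vary, within a bounded ratio, with the boundary component and the coefficient vector. Second, the top cohomology functor is represented by a $\cD$-module. This idea goes back to the study of cohomological dimension in projective space by Ogus \cite{Ogu} and Hartshorne \cite{Har}. We use Hecke correspondences to show that our $\cD$-module is a flat vector bundle, which the theorem of Borel and Serre then rules out. A theorem of Totaro \cite{Tot} supplies the uniformity needed to continue the induction.

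Section~\ref{sec-setup} fixes notation and collects the results we quote. In Section~\ref{sec-boundary} we decompose the boundary conditions into pieces of lower genus. Section~\ref{sec-upper} contains the upper bound. Section~\ref{sec-lower} contains the lower bound and the proof of Theorem~\ref{thm-main}. In Section~\ref{sec-app} we give applications to cusp forms, formal Fourier--Jacobi series and subvarieties.

\section{Set up and notation}\label{sec-setup}

We work over $\CC$. We write $\ee(x)=\exp(2\pi ix)$, and $\ell[u]=u^t\ell u$ for a symmetric matrix $\ell$ and a vector $u$.

\subsection{Cohomological dimension and partial ampleness}

If $f\colon Y\to X$ is a finite surjective morphism of normal varieties, then $\cd(Y)=\cd(X)$, because $f_*$ is exact and the trace splits $\cO_X\to f_*\cO_Y$. A line bundle is $q$-ample if and only if its pullback under a finite surjective morphism is. To check that $L$ is $q$-ample, it suffices to take $\cF=H^{-b}$ for one ample line bundle $H$ and all $b\ge0$. For these two facts see \cite[Section~2]{Ott}.

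\begin{lem}[{cf.\ \cite{Tot}}]\label{lem-uniform}
Let $L$ be a $q$-ample line bundle on a projective variety $Y$, and let $H$ be a sufficiently high power of an ample line bundle. There is a constant $\kappa$ with the following property. If $b\ge1$ and the coherent sheaf $\cG$ is $b$-regular with respect to $H$, then $H^i(Y,\cG\otimes L^m)=0$ for all $i>q$ and $m\ge\kappa b$.
\end{lem}

\begin{proof}
Totaro proves that $q$-ample line bundles are uniformly $q$-ample in characteristic zero \cite[Theorem~6.3]{Tot}. That is, there is $\kappa_0$ such that $H^i(Y,H^{-b}\otimes L^m)=0$ for $i>q$, $b\ge1$ and $m\ge\kappa_0b$. A $b$-regular sheaf $\cG$ is a quotient of $H^0(\cG\otimes H^b)\otimes H^{-b}$. The kernel is $(b+C)$-regular, where $C$ is the larger of $1$ and the regularity of $\cO_Y$. Repeating this $\dim Y$ times and shifting degrees gives the claim.
\end{proof}

\subsection{The Satake compactification}

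References for this subsection are \cite{Fre,Igu1,Igu2}. Give $\ZZ^{2g}$ its usual symplectic form. The \emph{standard Lagrangian} $\ZZ^g=\langle b_1,\dots,b_g\rangle$ is the one for which transvection along $u\in\ZZ^g$ acts on $\HH_g$ by $\tau\mapsto\tau+uu^t$.

All levels $N$ are multiples of $8$. Let $\Gamma_g(N)$ be the principal congruence subgroup, let $X_{g,N}=\Gamma_g(N)\backslash\HH_g$, and let $X^*_{g,N}$ be its Satake compactification. We drop $g$ from the notation when it is clear. The variety $X_N$ is smooth, and $X_N^*$ is normal and projective with boundary of codimension $g$.

The even theta constants transform under $\Gamma(N)$ with a common factor of automorphy of weight $1/2$. They have no common zero on $X_N^*$, and the metaplectic group $\Mp_{2g}(\ZZ)$ permutes them up to scalars. They therefore lift $\Gamma(N)$ to a normal subgroup of $\Mp_{2g}(\ZZ)$, compatibly with $\Gamma_{g-1}(N)\subset\Gamma_g(N)$. They also generate an ample line bundle $\lambda$ on $X_N^*$. Sections of $\lambda^k$ are modular forms of weight $k/2$, and $\omega_{X_N}\cong\lambda^{2g+2}$.

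A boundary point $x$ is represented by a rational isotropic subspace $W$, of some dimension $d\ge1$, and a point of $\HH_{g-d}$. Using $\Mp_{2g}(\ZZ)$, we may put $x$ in \emph{standard position}, so that $W$ is spanned by $b_{g-d+1},\dots,b_g$. Write
\[\tau=\begin{pmatrix}\tau_1&z_1\\ z_1^t&w_1\end{pmatrix},\qquad Y(\tau)=\im w_1-(\im z_1)^t(\im\tau_1)^{-1}\im z_1,\]
where $w_1$ has size $d$. For a small ball $V\subset\HH_{g-d}$ about the given point, and for large $T$, set
\[\Omega(V,T)=\{\tau\in\HH_g\mid \tau_1\in V,\ Y(\tau)[u]>T\text{ for all }0\ne u\in\ZZ^d\}.\]
Let $\Gamma_x$ be the subgroup of $\Gamma(N)$ that preserves $W$ and acts trivially on $W^\perp/W$. The factor of automorphy is trivial on $\Gamma_x$. The point $x$ has a basis of neighborhoods that meet $X_N$ in the sets $\Gamma_x\backslash\Omega(V,T)$.

A $\Gamma_x$-invariant holomorphic function on $\Omega(V,T)$ has an expansion
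\begin{equation}\label{eq-FJ}
f=\sum_\ell c_\ell(\tau_1,z_1)\,\ee(\tr \ell w_1),
\end{equation}
where $\ell$ runs through a lattice of rational symmetric $d\times d$ matrices. For a primitive $v\in W\cap\ZZ^{2g}=\ZZ^d$ and $t\in\frac1N\ZZ$, let $f_{v,t}$ be the sum of the terms with $\ell[v]=t$. We call $f_{v,t}$ the \emph{component of exponent $t$ along $v$}. It is an eigencomponent for the real transvections along $v$, so it does not depend on the coordinates.

\subsection{The perfect cone compactification}

Let $g\ge2$, and let $\pi\colon\ol X_N\to X_N^*$ be the toroidal compactification given by the perfect cone decomposition. Let $\Delta_N$ be its reduced boundary, and put $D=N\Delta_N$. We use the following facts \cite{AMRT,Mum,SB}.
\begin{itemize}
\item The variety $\ol X_N$ is projective and locally analytically toric. The components of $\Delta_N$ correspond to the $\pm\Gamma(N)$-orbits of primitive vectors. The component of $b_g$ has generic local equation $\ee(\tau_{gg}/N)$.
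\item The divisor $D$ is $\QQ$-Cartier and $-D$ is $\pi$-ample. The map $\ol X_N\to\ol X_8$ is finite and pulls $D$ back to $D$.
\item We have $\omega_{\ol X_N}\cong\lambda^{2g+2}(-\Delta_N)$.
\end{itemize}
In particular, $\ol X_N$ is klt and Cohen--Macaulay, so Serre duality and Kawamata--Viehweg vanishing \cite[Theorem~1-2-5]{KMM} apply to it. Fix positive integers $a,e$ such that $L=\cO(eD)$ is a line bundle on $\ol X_8$ and $H=\lambda^a\otimes L^{-1}$ is as in Lemma~\ref{lem-uniform}. We use the same letters for their pullbacks to $\ol X_N$.

\section{Decomposing the boundary}\label{sec-boundary}

In this section sheaves are analytic. We use GAGA without further comment.

\begin{defn}
A \emph{system of orders} $\mu$ of level $N$ on a finite dimensional vector space $E$ assigns to each primitive $v\in\ZZ^{2g}$ an increasing filtration $(E_v^t)_{t\in\RR}$ of $E$, subject to two conditions.
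\begin{enumerate}
\item The filtration depends only on the $\pm\Gamma(N)$-orbit of $v$.
\item For each rational Lagrangian there are a basis $(\epsilon_i)$ of $E$ and real numbers $\mu_i(v)$ such that $E_v^t=\langle\epsilon_i\mid\mu_i(v)\le t\rangle$ for all primitive $v$ in that Lagrangian.
\end{enumerate}
We call such a basis \emph{adapted}, and we call the numbers $\mu_i(v)$ the \emph{orders} of $\mu$. We only consider systems with positive orders.
\end{defn}

A function $f$ \emph{satisfies $\mu$ along $v$} if $f_{v,t}$ takes values in $E_v^t$ for every $t$. Let $\cM(k,\mu)$ be the subsheaf of $\lambda^k\otimes E$ on $X_N^*$ whose sections satisfy $\mu$ along every $v$. Its stalk at a boundary point in standard position consists of the $\Gamma_x$-invariant holomorphic functions $\sum f_i\epsilon_i$ on the sets $\Omega(V,T)$ such that every $\ell$ occurring in the expansion of $f_i$ obeys
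\begin{equation}\label{eq-support}
\ell[u]\ge\mu_i(u)\qquad\text{for all primitive }u\in\ZZ^d.
\end{equation}
If $E=\CC$ and all orders are equal to $m$, we write $\cM(k,m)$.

If $N$ divides $N'$, the sheaf $\cM(k,\mu)$ at level $N$ is the subsheaf of $\Gamma(N)/\Gamma(N')$-invariants in the direct image of the sheaf at level $N'$. So we may always raise the level when proving that a cohomology group vanishes or that a map is injective.

\begin{lem}\label{lem-dual}
Let $g\ge2$. For all integers $k$, $j$ and $r\ge0$ there is an isomorphism
\[H^{n-j}(\ol X_N,\lambda^{-k}\otimes L^r)^*\cong H^j\big(X_N^*,\cM(k+2g+2,\,re+\tfrac1N)\big),\]
compatible with the natural maps as $r$ varies.
\end{lem}

\begin{proof}
By Serre duality, the left side is $H^j$ of the sheaf
\[\omega_{\ol X_N}\otimes\lambda^k\otimes L^{-r}\cong\lambda^{k+2g+2}\big(-(re+\tfrac1N)D\big).\]
Its direct image under $\pi$ is the sheaf on the right, by the description of $\Delta_N$. Its higher direct images vanish by the relative Kawamata--Viehweg theorem, since $\pi$ is birational and $L^{-r}$ is $\pi$-nef.
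\end{proof}

The next statement is the one we prove by induction on $g$. Its constant must not depend on the level or on $E$.

\begin{thm}\label{thm-van}
For each $g\ge1$ and $\rho\ge1$ there is a constant $c(g,\rho)$ with the following property. Let $k\in\ZZ$ and $m\ge c(g,\rho)(|k|+1)$, and let $\mu$ be a system of any level $N$ with orders in $[m,\rho m]$. Then
\[H^j(X^*_{g,N},\cM(k,\mu))=0\qquad\text{for all }j<g.\]
\end{thm}

For $g=1$ this is the valence formula: a nonzero form of weight $k/2$ cannot vanish to order greater than $k/24$ at every cusp. The induction is completed in Section~\ref{sec-upper}. For the rest of this section, $g\ge2$.

\subsection{Raising one order}

Let $\mu$ have level $N$ and orders in $[m,\rho m]$, where $N^2>4\rho$. Let $\sigma$ be a $\pm\Gamma(N)$-invariant function on primitive vectors. Replacing each $\mu_i(u)$ by $\min(\mu_i(u),\sigma(u))$ gives a new system $\min(\mu,\sigma)$, with the same adapted bases.

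Fix $s\in\frac1N\ZZ$ with $m\le s<\rho m$. Suppose that $\sigma$ takes its values in $\{s,s+\frac1N\}$, and fix $v$ with $\sigma(v)=s$. Let $\sigma^+$ be obtained from $\sigma$ by raising its value to $s+\frac1N$ on the orbit of $\pm v$. Put
\[\nu=\min(\mu,\sigma),\qquad\nu^+=\min(\mu,\sigma^+),\qquad\ol E=E/E_v^s,\]
where $E_v^s$ refers to $\mu$. The orders of $\nu$ lie in $[m,\rho m]$.

For a primitive $u\in v^\perp$, give $\ol E$ the image of the filtration that $\nu$ attaches to $u$. Suppose that $(\epsilon_i)$ is adapted to a Lagrangian containing $v$. Then the images $\ol\epsilon_i$ of the vectors with $\mu_i(v)>s$ form a basis of $\ol E$. This basis splits the image filtrations for all $u$ in the Lagrangian, with orders $\nu_i(u)$. Moreover, $\nu_i(v)=s$ for these $i$.

We may assume that $v=b_g$. Write $\tau=\left(\begin{smallmatrix}\tau'&z\\ z^t&w\end{smallmatrix}\right)$ with $\tau'\in\HH_{g-1}$. Let $\iota\colon X^*_{g-1,N}\to X^*_{g,N}$ be the finite map onto the closure of the boundary stratum of $v$. We define a sheaf $\cJ$ on $X^*_{g-1,N}$. Its local sections are the $\ol E$-valued holomorphic functions
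\[F=\phi(\tau',z)\,\ee(sw)\]
that have weight $k/2$ for the stabilizer of $v$ in $\Gamma_g(N)$ and satisfy the image of $\nu$ along every primitive $u\in v^\perp$ with $u\ne\pm v$. As before, a condition is imposed only where the corresponding boundary stratum meets the open set in question.

\begin{lem}\label{lem-theta}
There are a multiple $N'$ of $N$ and a system $\mu'$ of genus $g-1$ and level $N'$, with orders in $[\frac m{6\rho},\rho m]$, such that $\cJ$ is a direct summand of the direct image of $\cM(k-1,\mu')$ under $X^*_{g-1,N'}\to X^*_{g-1,N}$.
\end{lem}

\begin{proof}
The stabilizer of $v$ is the semidirect product of $\Gamma_{g-1}(N)$ and a Heisenberg group. For $\beta\in\frac1{2sN}\ZZ^{g-1}/N\ZZ^{g-1}$, put
\[\vartheta_\beta(\tau)=\sum_{y\in\beta+N\ZZ^{g-1}}\ee\big(s\,\tau[(y,1)]\big),\]
and let $\Theta$ be the span of these functions. After rescaling $z$ and $w$, they are the usual theta functions of index $sN^2$. We recall the classical theta decomposition \cite{Igu2,Zie}. The functions $\phi(\tau',z)\ee(sw)$ that are invariant under the Heisenberg group are the sums $\sum h_\beta(\tau')\vartheta_\beta$, with unique holomorphic coefficients $h_\beta$. The space $\Theta$ is stable under the weight $1/2$ action of $\Mp_{2g-2}(\ZZ)$, and $\Gamma_{g-1}(N')$ fixes it pointwise for some $N'$.

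A section $F$ of $\cJ$ is thus an equivariant function $h$ of $\tau'$, of weight $(k-1)/2$, with values in $E'=\ol E\otimes\Theta$. It remains to express the boundary conditions in terms of $h$.

Choose a Lagrangian of $v^\perp/\ZZ v$. After applying an element of $\Mp_{2g-2}(\ZZ)$, we may assume that it is the standard one. Choose a basis of $E$ adapted to its preimage $\ZZ^g$, and write $F=\sum h_{i,\beta}\vartheta_\beta\ol\epsilon_i$. Let $\ol u\in\ZZ^{g-1}$ be primitive. The primitive vectors above positive multiples of $\ol u$ are the vectors $(r\ol u,j)$ with $r\ge1$ and $\gcd(r,j)=1$. Multiply the component of $h_{i,\beta}$ of exponent $t$ along $\ol u$ by the term of $\vartheta_\beta$ indexed by $y$. The product has exponent
\[r^2t+s(r\,y^t\ol u+j)^2\]
along $(r\ol u,j)$. These products cannot cancel, since distinct $y$ give distinct characters in $z$. Hence $F$ satisfies its conditions along all the vectors $(r\ol u,j)$ if and only if each $h_{i,\beta}$ has, along $\ol u$, only exponents at least
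\begin{equation}\label{eq-neworders}
\mu'_{i,\beta}(\ol u)=\sup_{y,r,j}\frac{\nu_i(r\ol u,j)-s(r\,y^t\ol u+j)^2}{r^2}.
\end{equation}

These orders and the basis $\ol\epsilon_i\otimes\vartheta_\beta$ define a filtration of $E'$ for each $\ol u$ in the Lagrangian. The filtration is independent of all choices. Indeed, $\xi$ lies in its $t$-th step exactly when $\psi\xi$ satisfies the conditions above for every scalar function $\psi(\tau')$ whose exponents along $\ol u$ are rational and at least $t$. The group $\Gamma_{g-1}(N')$ fixes $\Theta$ and preserves $\nu$, so these filtrations form a system $\mu'$ of level $N'$. Then $\cJ$ is the sheaf of $\Gamma_{g-1}(N)/\Gamma_{g-1}(N')$-invariants in the direct image of $\cM(k-1,\mu')$.

Finally, \eqref{eq-neworders} is at most $\rho m$. For the lower bound, fix $y$. By Dirichlet's approximation theorem there are coprime $r,j$ with $1\le r\le2\sqrt\rho$ and $|r\,y^t\ol u+j|\le1/(2\sqrt\rho)$. For this choice the fraction in \eqref{eq-neworders} is at least $(m-m/4)/(4\rho)\ge m/(6\rho)$.
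\end{proof}

\begin{lem}\label{lem-exact}
Sending $f$ to $f_{v,s}$ modulo $E_v^s$ gives an exact sequence
\[0\longrightarrow\cM(k,\nu^+)\longrightarrow\cM(k,\nu)\longrightarrow\iota_*\cJ\longrightarrow0.\]
\end{lem}

\begin{proof}
Away from the image of $\iota$, the first two sheaves agree. At a point $x$ of the image, we may assume that $x$ is in standard position and that $v=b_g\in W$. The vectors of $W$ in the orbit $\Gamma(N)v$ are congruent to $v$ modulo $N$, so they form a single $\Gamma_x$-orbit. It follows that $x$ has a single preimage under $\iota$.

The set $\Omega(V,T)$ projects onto the product of $\CC^{g-1}$ with the corresponding set in genus $g-1$. Thus $f\mapsto f_{v,s}$ does define a map to $\iota_*\cJ$, and its kernel is $\cM(k,\nu^+)$.

We prove surjectivity. Using an adapted basis, it suffices to lift a germ $F\ol\epsilon_i$ with $F$ scalar. The function $F$ is defined on some $\Omega(V,T)$ and is invariant under the stabilizer $\Gamma_{x,v}$ of $v$ in $\Gamma_x$. Each $\ell$ in its expansion satisfies $\ell[v]=s$ and $\ell[u]\ge\nu_i(u)\ge m$ for all primitive $u\in\ZZ^d$. Consider
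\[f=\sum_{\gamma\in\Gam_{x,v}\backslash\Gamma_x}F\circ\gamma,\qquad\text{where }\Gam_{x,v}=\Gamma_{x,v}.\]

The summands have disjoint sets of indices $\ell$. Otherwise we would have $\ell[v']=\ell[v'']=s$ for two distinct vectors $v'\equiv v''\pmod N$. Then $u=(v'-v'')/N$ would be a nonzero integral vector with $\ell[u]\le4s/N^2<m$, which is impossible. So $f$ is a single series of the form \eqref{eq-FJ}. It is $\Gamma_x$-invariant, it obeys \eqref{eq-support} for $\nu_i$, and $f_{v,s}=F$.

It remains to check convergence. After shrinking $V$ and increasing $T$, the function $F=\sum h_\beta\vartheta_\beta$ is bounded on $\Omega(V,T)$. Indeed, the $h_\beta$ are holomorphic at the boundary by Lemma~\ref{lem-theta}, so they are bounded there. The $\vartheta_\beta$ are bounded because the minimum of $\im\tau$ on $\ZZ^g\setminus\{0\}$ is bounded below. If $|F|\le C$, then every term in the expansion of every $F\circ\gamma$ is bounded by $C$ on $\Omega(V,T)$.

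Now let $\tau\in\Omega(V,2T)$. Replacing $w_1$ by $w_1-\frac i2Y(\tau)$ gives a point of $\Omega(V,T)$. Hence the term of $f$ with index $\ell$ has absolute value at most $C\exp(-\pi\tr\ell Y(\tau))$ at $\tau$. The indices are positive definite and lie in a lattice, so the series converges locally uniformly on $\Omega(V,2T)$. Thus $f\epsilon_i$ is the required lift.
\end{proof}

\begin{prop}\label{prop-inj}
Assume Theorem~\ref{thm-van} in genus $g-1$. For each $\rho\ge1$ there is a constant $c_1(\rho)$ with the following property. If $m\ge c_1(\rho)(|k|+1)$ and $\mu$ is a system of any level $N$ with orders in $[m,\rho m]$, then
\[H^j(X_N^*,\cM(k,\mu))\longrightarrow H^j(X_N^*,\cM(k,m))\otimes E\]
is injective for all $j<g$.
\end{prop}

\begin{proof}
Raise the level so that $N^2>4\rho$. If $\sigma$ is the least element of $\frac1N\ZZ$ that is at least $m$, then $\cM(k,\min(\mu,\sigma))=\cM(k,m)\otimes E$. Raise $\sigma$ by $\frac1N$ on one orbit at a time, always choosing an orbit where it is smallest. After finitely many steps we reach $\cM(k,\mu)$. By Lemma~\ref{lem-exact}, the kernel on $H^j$ at each step is a quotient of some $H^{j-1}(\cJ)$. By Lemma~\ref{lem-theta} and the hypothesis, this group vanishes for $j<g$ if we take $c_1(\rho)=12\rho\,c(g-1,6\rho^2)$.
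\end{proof}

\section{Upper bounds on the cohomological dimension}\label{sec-upper}

In this section $g\ge2$, and we assume Theorem~\ref{thm-van} in genus $g-1$. Write $X=X_8$, $X^*=X_8^*$ and $\ol X=\ol X_8$. Sheaves are now algebraic.

\begin{lem}\label{lem-growth}
There is a positive integer $c_2$ such that the map
\[H^i(\ol X,\lambda^{-k}\otimes L^r)\longrightarrow H^i(\ol X,\lambda^{-k}\otimes L^{r+1})\]
is surjective whenever $i>n-g$ and $r\ge c_2(|k|+1)$. Consequently, for $i>n-g$ the space $H^i(X,\lambda^{-k})$ is finite dimensional, and its dimension is $O(k^n)$ as $k\to\infty$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem-dual}, the first assertion is dual to Proposition~\ref{prop-inj} with $\rho=2$. The direct limit of these groups over $r$ is $H^i(X,\lambda^{-k})$. So this space is finite dimensional, and for $k\ge1$ it is a quotient of $H^i(\ol X,(\lambda^{-1}\otimes L^{2c_2})^k)$. The latter has dimension $O(k^n)$ \cite[Example~1.2.33]{Laz}.
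\end{proof}

The next lemma holds for any smooth variety.

\begin{lem}\label{lem-W}
Let $Y$ be a smooth variety of dimension $n$, and let $q=\cd(Y)$. There is a nonzero quasi-coherent sheaf $\cW_Y$ such that
\[H^q(Y,\cF)^*\cong\Hom(\cF,\cW_Y),\]
naturally in the quasi-coherent sheaf $\cF$. If $\cW_Y$ is a vector bundle, then $Y$ carries a flat algebraic vector bundle with nonzero algebraic de Rham cohomology in degree $n+q$.
\end{lem}

\begin{proof}
The functor $H^q(Y,-)$ is right exact and commutes with direct sums. Its dual therefore takes colimits to limits, and is representable because quasi-coherent sheaves form a Grothendieck category. Let $\cW=\cW_Y$ represent it, and let $t\colon H^q(Y,\cW)\to\CC$ be the universal functional. Both are nonzero.

For a map $\varphi\colon\cF\to\cW$ of sheaves of vector spaces, put $[\varphi]=t\circ H^q(\varphi)$. When $\cF$ is quasi-coherent, each functional on $H^q(Y,\cF)$ equals $[\varphi]$ for a unique $\cO$-linear $\varphi$.

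Let $\cD$ be the sheaf of differential operators. Give $\cF\otimes_\cO\cD$ its right $\cO$-module structure, and define a $\CC$-linear map
\[\eta_\cF\colon\cF\otimes\cD\to\cF,\qquad f\otimes P\mapsto P(1)f.\]
There is a unique $\cO$-linear map $\alpha\colon\cW\otimes\cD\to\cW$ with $[\alpha]=[\eta_\cW]$. We claim that it makes $\cW$ a right $\cD$-module. By uniqueness, $\alpha(w\otimes1)=w$. Let $M\colon\cW\otimes\cD\otimes\cD\to\cW\otimes\cD$ be given by composing operators. Then
\[[\alpha(\alpha\otimes1)]=[\eta_\cW(\alpha\otimes1)]=[\alpha\,\eta_{\cW\otimes\cD}]=[\eta_\cW\,\eta_{\cW\otimes\cD}]=[\eta_\cW M]=[\alpha M].\]
The first and last maps are $\cO$-linear, so they are equal. This proves the claim.

Suppose that $\cW$ is a vector bundle. Then $\cW\otimes\omega_Y^{-1}$ is a flat bundle. Up to sign, the last map in its de Rham complex is
\[\delta\colon\cW\otimes T_Y\to\cW,\qquad w\otimes\theta\mapsto\alpha(w\otimes\theta).\]
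Since $\theta(1)=0$, we have $[\delta]=0$. Thus $H^q(\delta)$ is not surjective. No term of the de Rham complex has cohomology above degree $q$, so the cokernel of $H^q(\delta)$ is the de Rham cohomology in degree $n+q$.
\end{proof}

\begin{prop}\label{prop-cd}
We have $\cd(X)\le n-g$.
\end{prop}

\begin{proof}
Suppose that $q=\cd(X)>n-g$, and let $\cW=\cW_X$. Write $K$ for the canonical bundle of $X$ or of any finite \'etale cover. It extends to the ample, globally generated line bundle $\lambda^{2g+2}$ on $X^*$. By Lemma~\ref{lem-growth}, $\Hom(K^{-l},\cW)$ has finite dimension, and this dimension is $O(l^n)$. We will show that $\cW$ is a vector bundle.

For $l\ge0$, let $\cV_l\subseteq\cW$ be the sum of the images of all maps
\[f_*\cO_Y\otimes K^{-l}\longrightarrow\cW,\]
where $f\colon Y\to X$ ranges over all finite \'etale covers. As $K$ is ample and globally generated, the $\cV_l$ increase with $l$ and their union is $\cW$.

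Each $\cV_l$ is coherent. To see this, extend $f$ to a morphism $\tilde f\colon\tilde Y\to X^*$ with $\tilde Y$ smooth and projective. By Grauert--Riemenschneider and Kawamata--Viehweg vanishing, $\tilde f_*\omega_{\tilde Y}$ is $(n+1)$-regular with respect to $\lambda^{2g+2}$. So $f_*\cO_Y\otimes K^{n+2}$ is globally generated on $X$, whatever $f$ is. Hence $\cV_l$ lies in the subsheaf generated by the finite dimensional space $\Hom(K^{-l-n-2},\cW)$.

Next, let $p\colon X'\to X$ be a finite \'etale cover. Then $p^*$ is right adjoint to $p_*$, so $p^*\cW\cong\cW_{X'}$. This isomorphism carries $p^*\cV_l$ onto the subsheaf of $\cW_{X'}$ defined in the same way. One inclusion follows by pulling back covers of $X$. The other follows by composing covers of $X'$ with $p$ and using the adjunction.

Given $\gamma\in\Sp_{2g}(\QQ)$, take $X'=(\Gamma(8)\cap\gamma^{-1}\Gamma(8)\gamma)\backslash\HH_g$. The maps $\tau\mapsto\tau$ and $\tau\mapsto\gamma\tau$ induce two finite \'etale morphisms $X'\to X$. By the previous paragraph, the two pullbacks of $\cV_l$ are isomorphic, as are the two pullbacks of $\cV_{l+1}/\cV_l$. The fiber dimensions of these sheaves therefore give $\Sp_{2g}(\QQ)$-invariant upper semicontinuous functions on $\HH_g$. All orbits are dense, so these functions are constant. Thus $\cV_l$ and $\cV_{l+1}/\cV_l$ are locally free.

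If $\cV_l$ has rank $R$, it contains $(K^{-b})^{\oplus R}$ for some $b$. Then
\[\dim\Hom(K^{-r},\cW)\ge R\cdot\dim H^0(X^*,\lambda^{(2g+2)(r-b)})\]
for all $r$. Letting $r\to\infty$ and using the bound $O(r^n)$, we see that $R$ is bounded independently of $l$. So $\cV_{l+1}/\cV_l$ has rank zero for large $l$, and is therefore zero. Hence $\cW$ is a vector bundle.

By Lemma~\ref{lem-W}, some flat algebraic bundle $\cE$ on $X$ has nonzero de Rham cohomology in degree $n+q$. This bundle has regular singularities. Indeed, it is analytically isomorphic to a regular flat bundle \cite[II.5.9]{Del}. Since $X^*$ is normal and its boundary has codimension at least two, the isomorphism extends to the reflexive extensions on $X^*$ \cite{Ser}, and is then algebraic by GAGA.

Deligne's comparison theorem \cite[II.6.2]{Del} now gives a local system on $X(\CC)$ with nonzero cohomology in degree $n+q$. But $X(\CC)$ is a classifying space for $\Gamma(8)$, and this group has cohomological dimension $2n-g$ \cite[Section~11.4]{BS}. So $q\le n-g$, a contradiction.
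\end{proof}

\begin{prop}\label{prop-ample}
The line bundle $L$ on $\ol X$ is $(n-g)$-ample.
\end{prop}

\begin{proof}
Fix $k$ and $i>n-g$. The spaces $H^i(\ol X,\lambda^{-k}\otimes L^r)$ are finite dimensional. The maps between them are eventually surjective by Lemma~\ref{lem-growth}, and their direct limit is zero by Proposition~\ref{prop-cd}. So they vanish for $r\gg0$. Since $H^{-b}\otimes L^r=\lambda^{-ab}\otimes L^{r+b}$, this suffices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-van}]
The case $g=1$ was noted after the statement. Let $g\ge2$ and assume the theorem in genus $g-1$, so that the results of this section apply.

Let $p\colon\ol X_N\to\ol X$ be the natural map. The class
\[bH-k\lambda-K_{\ol X_N}\sim_\QQ bH-(k+2g+2)\lambda+D/N\]
is pulled back from $\ol X$. It is ample for $b\ge c_3(|k|+1)$, with $c_3$ independent of $N$ and $k$. By Kawamata--Viehweg vanishing, the regularity of $p_*\lambda^{-k}$ is at most $c_3(|k|+1)+n$. By Proposition~\ref{prop-ample} and Lemma~\ref{lem-uniform}, there is a constant $c_4$, independent of $N$ and $k$, such that
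\[H^i(\ol X_N,\lambda^{-k}\otimes L^r)=0\qquad\text{for }i>n-g\text{ and }r\ge c_4(|k|+1).\]
By Lemma~\ref{lem-dual}, there is then a constant $c_5$ such that
\begin{equation}\label{eq-constant}
H^j\big(X_N^*,\cM(k,re+\tfrac1N)\big)=0\qquad\text{for }j<g\text{ and }r\ge c_5(|k|+1).
\end{equation}

Now let $\mu$ have orders in $[m,\rho m]$, with $m\ge2e$. Choose an integer $r$ such that $m'=re+\frac1N$ lies in $[m/2,m]$. The orders of $\mu$ lie in $[m',2\rho m']$. If $m/(|k|+1)$ exceeds a constant depending only on $g$ and $\rho$, then Proposition~\ref{prop-inj} and \eqref{eq-constant} both apply to $m'$. For $j<g$, the first embeds $H^j(\cM(k,\mu))$ in $H^j(\cM(k,m'))\otimes E$, and the second says that this group is zero.
\end{proof}

With the induction complete, Propositions~\ref{prop-cd} and~\ref{prop-ample} hold for all $g\ge2$.

\section{Lower bounds on the cohomological dimension}\label{sec-lower}

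The lower bound is the topological obstruction. It is not new, and we include the short proof. The reduction of the Steinberg module modulo a prime follows Lee and Szczarba \cite{LS}.

\begin{prop}\label{prop-lower}
We have $\cd(X_8)\ge n-g$.
\end{prop}

\begin{proof}
By \cite[Section~11.4]{BS}, $\Gamma(8)$ is a duality group of dimension $2n-g$. Its dualizing module is the Steinberg module $\mathrm{St}$, the top reduced homology of the building of isotropic subspaces of $\QQ^{2g}$. So $H^{2n-g}(X_8(\CC),\CC)$ is the space of $\Gamma(8)$-coinvariants of $\mathrm{St}\otimes\CC$.

Reduction modulo $2$ gives a $\Gamma(8)$-invariant simplicial map to the building of $\Sp_{2g}(\mathbb F_2)$, which has the same dimension. It is injective on the apartment of coordinate subspaces, so the class of that apartment has nonzero image. The coinvariants are therefore nonzero.

By the algebraic de Rham theorem, $H^i(X_8,\Omega^p)\ne0$ for some $i,p$ with $i+p=2n-g$. As $p\le n$, we have $i\ge n-g$.
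\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
For $g=1$ the varieties in question are affine curves. For $g\ge2$, Propositions~\ref{prop-cd} and~\ref{prop-lower} give $\cd(X_8)=n-g=g(g-1)/2$. Every arithmetic subgroup is commensurable with $\Gamma(8)$, and finite surjective morphisms of normal varieties preserve cohomological dimension. This proves (1).

The variety $\ol X_8$ is finite over the perfect cone compactification of $\cA_g$, and the boundary pulls back to a positive multiple of $D$. So the boundary is $(n-g)$-ample by Proposition~\ref{prop-ample}. Conversely, if $L$ is $q$-ample, then the direct limit description of the cohomology of $X_8$ gives $\cd(X_8)\le q$. This proves (2).
\end{proof}

\section{Applications}\label{sec-app}

Throughout this section $g\ge2$. We first restate the main theorem in terms of local cohomology.

\begin{cor}\label{cor-cusp}
Let $R=\bigoplus_kH^0(X_N^*,\lambda^k)$, and let $I\subset R$ be the ideal of cusp forms. The largest $i$ with $H^i_I(R)\ne0$ is $g(g-1)/2+1$.
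\end{cor}

\begin{proof}
For $i\ge1$ we have $H^{i+1}_I(R)=\bigoplus_{k\in\ZZ}H^i(X_N,\lambda^k)$. These groups vanish for $i>\cd(X_N)$. They do not all vanish for $i=\cd(X_N)$, because $H^i$ is then right exact and every coherent sheaf is a quotient of a sum of powers of $\lambda$.
\end{proof}

The next corollary is a Lefschetz theorem for the boundary. For $j=0$ it says that formal Fourier--Jacobi series converge, as in \cite{BR1,BR2,Fan}.

\begin{cor}
Let $\cE$ be a vector bundle on $\ol X_N$. The map
\[H^j(\ol X_N,\cE)\longrightarrow\varprojlim_rH^j\big(\ol X_N,\cE/(\cE\otimes L^{-r})\big)\]
is bijective for $j\le g-2$ and injective for $j=g-1$.
\end{cor}

\begin{proof}
The group $H^j(\ol X_N,\cE\otimes L^{-r})$ is dual to $H^{n-j}(\ol X_N,\omega_{\ol X_N}\otimes\cE^\vee\otimes L^r)$. It vanishes for $j<g$ and $r\gg0$, since $L$ is $(n-g)$-ample. Apply the long exact sequence.
\end{proof}

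The Borel--Serre bound also extends from $X_N$ to its subvarieties.

\begin{cor}
Let $Y\subseteq X_N$ be a smooth closed subvariety, and let $\mathbb L$ be a complex local system of finite rank on $Y(\CC)$. Then $H^i(Y(\CC),\mathbb L)=0$ for $i>\dim Y+g(g-1)/2$.
\end{cor}

\begin{proof}
By \cite{Del}, these groups are the algebraic de Rham cohomology groups of a flat bundle on $Y$. The de Rham complex has length $\dim Y$, and $\cd(Y)\le\cd(X_N)=g(g-1)/2$.
\end{proof}

As in \cite{DJ}, the cohomological dimension bounds the number of equations from below. Thus any set of cusp forms with no common zero in $\HH_g$ has at least $g(g-1)/2+1$ elements. Corollary~\ref{cor-cusp} shows that local cohomology cannot improve this bound. We do not know whether it is attained for all $g$.

\end{document}
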